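\documentclass[11pt]{article}
\usepackage[letterpaper,hmargin=1in,vmargin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\title{On the Number of Faces of Polytopes That Approximate\\ Matrix Norms and Spectrahedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RE}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ang}[1]{\left\langle #1 \right\rangle}
\newcommand{\floor}[1]{\left\lfloor #1\right\rfloor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\relint}{relint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\maketitle

\begin{abstract}
Every symmetric convex body in $\RE^n$ is approximated to within a constant factor by a polytope with $2^{O(n)}$ vertices, and also by one with $2^{O(n)}$ facets. For the Euclidean ball, $2^{O(n)}$ faces of all dimensions are enough. We show that this last fact does not extend to general bodies, no matter how large a constant factor is allowed, and that it fails for the standard bodies of semidefinite optimization. A polytope that approximates the unit ball of the operator norm or the trace norm on $m \times m$ matrices, or the set of $m \times m$ density matrices, to within a factor $D$ has $m^{\Omega(m^2/D^4)}$ faces. For fixed $D > 1$ this is optimal up to the constant in the exponent. A similar bound holds for every Schatten norm other than the Euclidean one. As a consequence, some symmetric bodies in $\RE^n$ are at Banach--Mazur distance $\Omega(\log^{1/4} n)$ from all polytopes with $2^{O(n)}$ faces.

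The proof studies the nearest-point map of the polytope, whose Jacobian is a field of orthogonal projections. An entropy argument shows that, if there are few faces, then the Gaussian averages of this field at a suitable scale are still close to projections. A curvature identity then forces a partial trace of the averaged field to vary slowly. From this we deduce that the polytope cannot separate a Gaussian matrix from a random matrix of low rank, whereas the operator norm ball does separate them.
\end{abstract}

\bigskip
\noindent\textbf{Keywords:} Convex polytopes, face numbers, matrix norms, spectrahedra, Banach--Mazur distance
\bigskip

\section{Introduction} \label{s:intro}

Replacing a convex body by a polytope is a basic step in both convex geometry and optimization. It is how a norm is replaced by a maximum of finitely many linear functionals, and how a semidefinite program is replaced by a linear one. When the dimension is large, one usually has to settle for a coarse approximation. We ask how complicated the polytope must be even then.

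Let $K \subset \RE^n$ be a convex body with the origin in its interior, and let $D \ge 1$. A polytope $P$ is a \emph{$D$-approximating polytope} for $K$ if $K \subseteq P \subseteq DK$. We measure the complexity of $P$ by $N(P)$, the number of its nonempty faces of all dimensions, including $P$ itself. The dimension is not fixed. Unless stated otherwise, the letters $c$ and $C$ and the constants hidden in asymptotic notation are positive absolute constants, and logarithms are natural.

Earlier bounds fall into two groups. In the first, the dimension is constant and the error tends to zero. Here the total number of faces is well understood. Arya, Arya, da Fonseca, and Mount~\cite{AAFM22} proved that a body of unit diameter can be approximated to Hausdorff distance $\eps$ with $C_n/\eps^{(n-1)/2}$ faces, where $C_n$ depends on $n$, and this dependence on $\eps$ is optimal. In the second group the dimension grows, and what is counted is usually vertices or facets. A packing argument gives every symmetric body a $2$-approximating polytope with at most $5^n$ vertices, and polarity gives one with at most $5^n$ facets. Barvinok~\cite{Bar14} and Nasz\'odi, Nazarov, and Ryabogin~\cite{NNR20} sharpened these bounds and extended them to bodies without symmetry. For lower bounds, see Litvak, Rudelson, and Tomczak-Jaegermann~\cite{LRT14} and Huang and Rudelson~\cite{HuR26}.

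Much less is known about the total number of faces in high dimensions. Every $n$-dimensional polytope has more than $2^n$ faces, so $2^{O(n)}$ is the best one can hope for. The Euclidean ball attains this bound. By Kashin's theorem~\cite{Kas77}, it is approximated to within an absolute constant by a section of the $2n$-dimensional cross-polytope, and such a section has at most $9^n$ faces. This raises the question that we address. \emph{Is there a constant $D$ such that every symmetric convex body in $\RE^n$ has a $D$-approximating polytope with $2^{O(n)}$ faces?} A negative answer cannot come from a lower bound on the number of vertices alone, or of facets alone, since either number can be made exponential.

We show that the answer is negative, already for the bodies that arise most often in semidefinite optimization. For $1 \le q \le \infty$, the \emph{Schatten norm} $\|A\|_q$ of $A \in \RE^{m \times m}$ is the $\ell_q$ norm of its singular values. We write $S_q^m$ for its unit ball. The cases $q = \infty$ and $q = 1$ are the \emph{operator norm} and the \emph{trace norm}. The \emph{factorization norm} $\gamma_2(A)$ is the infimum, over all factorizations $A = UV$, of the largest row length of $U$ times the largest column length of $V$. The \emph{spectraplex} of order $m$ (the set of real density matrices) consists of the positive semidefinite $m \times m$ matrices of unit trace. The \emph{elliptope} consists of those with unit diagonal. We regard these two sets as bodies in their affine hulls, with the origin at $I/m$ and $I$, respectively.

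Polyhedral approximations of such bodies have been studied under other measures of complexity. Aubrun and Szarek~\cite{AuS17} showed that approximating the set of density matrices to within a constant factor takes $2^{\Theta(m)}$ vertices, and equally many facets. Fawzi~\cite{Faw21} showed that the approximating polytope has extension complexity $2^{\Omega(\sqrt{m})}$. Since the dimension is $\Theta(m^2)$, these results do not improve on the trivial bound $N(P) = 2^{\Omega(m^2)}$. Our main result determines the order of $\log N(P)$ for the best approximating polytope, for every fixed approximation factor.

\begin{theorem} \label{thm:main}
Let $m \ge 4$ and $D \ge 1$, and let $P$ be a $D$-approximating polytope for a body $K$.
\begin{enumerate}[label=(\roman*)]
\item If $K$ is the unit ball of the operator norm, the trace norm, or the factorization norm on $\RE^{m \times m}$, or the spectraplex or the elliptope of order $m$, then
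\[
  \log N(P) ~\ge~ \frac{c \, m^2 \log m}{D^4}.
\]
\item If $K = S_q^m$ with $q \ne 2$, and $\theta = |1/2 - 1/q|$, then $\log N(P) \ge c \, (10D)^{-2/\theta} \, m^2 \log m$.
\end{enumerate}
Conversely, for $0 < \eps \le 1$, each of these bodies has a $(1+\eps)$-approximating polytope with $\log N(P) = O(m^2 \log (m/\eps))$.
\end{theorem}

Thus $q = 2$ is the only value for which the balls $S_q^m$ have constant-factor approximations whose number of faces is exponential in the dimension. Because the dependence on $D$ is explicit, the theorem also applies to factors that grow with the dimension. Recall that the \emph{Banach--Mazur distance} between two $n$-dimensional bodies $K$ and $P$ is the infimum of those $D$ for which some affine image of $P$ contains $K$ and lies in a translate of $DK$.

\begin{theorem} \label{thm:bm}
For every $n \ge 16$ there is a symmetric convex body in $\RE^n$ whose Banach--Mazur distance from any $n$-dimensional polytope $P$ is at least
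\[
  c \left( \frac{n \log n}{\log N(P)} \right)^{1/4}.
\]
In particular, for each fixed $a$, its distance from the polytopes with at most $2^{an}$ faces grows at least as fast as a constant multiple of $\log^{1/4} n$.
\end{theorem}

Our main tool is the nearest-point map of a polytope. Its Jacobian is the orthogonal projection onto the directions of the face that contains the nearest point. Milo~\cite{Mil26} recently used the trace of this Jacobian to bound numbers of facets. We use instead the fact that the Jacobian is both idempotent and a Hessian. To exploit this we apply the divergence form of the $2 \times 2$ minors of a Hessian, known as the \emph{very weak Hessian} (see Iwaniec~\cite{Iwa01}, and Lewicka~\cite{Lew22} for arbitrary dimension). The idea of smoothing a map and controlling its curvature through the resulting quadratic defect is familiar from rigidity theorems for isometric embeddings~\cite{CDS12}. We choose the smoothing scale by an entropy argument of the type used in stochastic localization~\cite{Eld20,ElM22}.

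Section~\ref{s:prelim} collects the facts we need about polytopes and Gaussian measure, and it gives the easy upper bound. Section~\ref{s:rigid} proves a rigidity lemma that holds for all polytopes in $\RE^{m \times m}$. Section~\ref{s:approx} derives the two theorems from this lemma, and Section~\ref{s:conclusion} lists some questions that remain.

\section{Geometric and Gaussian Preliminaries} \label{s:prelim}

We write $|\cdot|$ for the Euclidean norm of a vector, a matrix, or a higher-order array, and $\ang{\cdot,\cdot}$ for the corresponding inner product. Thus, if $f$ is a matrix-valued function, $|\nabla f|^2$ is the sum of the squares of all first partial derivatives of all entries of $f$. For a random vector or matrix $Y$, let $\Var Y = \EE|Y - \EE Y|^2$. The support function of $P$ is $h_P(y) = \max_{x \in P} \ang{x,y}$, and $P^\circ$ is its polar.

The first lemma lists standard properties of faces (see, e.g.,~\cite{Zie95}).

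\begin{lemma} \label{lem:faces}
Let $P \subset \RE^n$ be a polytope with the origin in its interior. Then $N(P) \ge 2^n$, $N(P^\circ) = N(P)$, and $N(P \cap E) \le N(P)$ for every linear subspace $E$.
\end{lemma}

The upper bound in Theorem~\ref{thm:main} comes from the usual rounding to a grid. Let $B$ denote the Euclidean unit ball.

\begin{lemma} \label{lem:upper}
Let $K \subset \RE^n$ be a convex body with $rB \subseteq K \subseteq \rho r B$, and let $0 < \eps \le 1$. Then $K$ has a $(1+\eps)$-approximating polytope with at most $(16 \rho \, n^{3/2}/\eps)^n$ faces.
\end{lemma}

\begin{proof}
Scale so that $r = 1$. Take a cubical grid of side $s = \eps/\sqrt{n}$, and let $P$ be the convex hull of the cubes that meet $K$. Then $K \subseteq P \subseteq K + \eps B \subseteq (1+\eps)K \subseteq 2\rho B$. Triangulate $P$ without adding vertices. Each $n$-simplex has volume at least $s^n/n!$, so there are at most $n!\,(4\rho/s)^n$ of them. Every face of $P$ is the smallest face containing some simplex of the triangulation. Hence $N(P) \le 2^{n+1} n! \, (4\rho/s)^n$, which is within the stated bound.
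\end{proof}

All the bodies of Theorem~\ref{thm:main} satisfy the hypothesis with $n \le m^2$ and $\rho \le m$. This proves the last assertion of that theorem.

We will use the following well-known facts. In them, $g$ denotes a standard Gaussian vector. References are~\cite{BGL14} for (G1), \cite{BrL76} for (G2), \cite{BLM13} for (G3), and~\cite{Ver18,DaS01,BLM13} for (G4) and (G5).

\begin{enumerate}[label=(G\arabic*)]
\item Let $f$ be a Lipschitz map into a Euclidean space, and let $a_d$ be the squared $L^2$ norm of the degree-$d$ part of its Hermite expansion. Then $\Var f(g) = \sum_{d \ge 1} a_d$, $\EE|\nabla f(g)|^2 = \sum_{d \ge 1} d\, a_d$, and $|\EE \nabla f(g)|^2 = a_1$. In particular, $\Var f(g) \le \EE|\nabla f(g)|^2$.

\item If $g$ is conditioned to lie in a convex set of positive measure, then its covariance matrix is at most $I$ in the semidefinite order.

\item A probability measure with mean $\mu$ has relative entropy at least $|\mu|^2/(2\tau^2)$ with respect to the law of $\tau g$.

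\item Let $Y_t$, $0 \le t \le 1$, be centered Gaussian vectors with covariance matrices $\Sigma + t\Sigma'$. If $f$ is smooth and its derivatives of positive order are bounded, then $\frac{d}{dt}\EE f(Y_t) = \frac{1}{2}\ang{\Sigma', \EE \nabla^2 f(Y_t)}$.

\item Let $G$ be an $s \times t$ matrix of independent standard Gaussians. Then $\EE\|G\|_\infty \le \sqrt{s} + \sqrt{t}$, and $\|G\|_\infty$ exceeds $\sqrt{s} + \sqrt{t} + u$ with probability at most $e^{-u^2/2}$. The largest row length of $G$ has expectation at most $\sqrt{t} + \sqrt{2 \log s}$.
\end{enumerate}

From now on $P$ is a polytope in $\RE^{m \times m}$, where $m \ge 2$, and $G$ is a standard Gaussian $m \times m$ matrix. Let $\pi(y)$ be the point of $P$ nearest to $y$. The map $\pi$ is bounded and $1$-Lipschitz. The \emph{cell} of a face $F$ is the set $\pi^{-1}(\relint F)$. It is the Minkowski sum of $\relint F$ and the normal cone of $F$, so it is convex and has nonempty interior. The $N(P)$ cells partition the space, and on the cell of $F$ the map $\pi$ is the orthogonal projection onto the affine hull of $F$. Therefore, for almost every $y$, the Jacobian $\Pi(y)$ of $\pi$ is an orthogonal projection of $\RE^{m \times m}$ that depends only on the cell containing $y$.

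Define the \emph{potential} of $P$ to be the convex function
\begin{equation} \label{eq:potential}
  \varphi(y) ~=~ \max_{x \in P} \left( \ang{x,y} - \frac{|x|^2}{2} \right).
\end{equation}
The maximum is attained only at $x = \pi(y)$, and so $\nabla \varphi = \pi$. For $\sigma > 0$, let
\[
  \varphi_\sigma(w) ~=~ \EE\,\varphi(w + \sigma G), \qquad
  H_\sigma ~=~ \nabla^2 \varphi_\sigma, \qquad
  R_\sigma ~=~ H_\sigma - H_\sigma^2 .
\]
The function $\varphi_\sigma$ is smooth, and its derivatives of positive order are bounded because $\pi$ is bounded. The matrices $H_\sigma$ and $R_\sigma$ have size $m^2 \times m^2$, with rows and columns indexed by pairs $ij$. We call $R_\sigma$ the \emph{defect} at scale $\sigma$. It measures how far $H_\sigma$ is from being a projection.

\begin{lemma} \label{lem:defect}
For every $w \in \RE^{m \times m}$ and $\sigma > 0$:
\begin{enumerate}[label=(\alph*)]
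\item $R_\sigma(w)$ is positive semidefinite, and $\tr R_\sigma(w) = \Var \Pi(w + \sigma G) \le m^2$.
\item $|\nabla H_\sigma(w)|^2 \le \sigma^{-2} \tr R_\sigma(w)$.
\item If $\sigma < 1$, then $H_1(w) = \EE\, H_\sigma(w + \sqrt{1-\sigma^2}\, G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Abbreviate $\Pi = \Pi(w + \sigma G)$ and $H = H_\sigma(w)$. Since $\pi$ is Lipschitz, $H = \EE\,\Pi$. This gives (c), and it shows that the eigenvalues of $H$ lie in $[0,1]$. Since $|\Pi|^2 = \tr \Pi$, we have $\tr R_\sigma(w) = \EE|\Pi|^2 - |H|^2$, which gives (a). Differentiating the Gaussian density yields $\partial_{ij} H_\sigma(w) = \sigma^{-1} \EE[(\Pi - H)\, G_{ij}]$. The variables $G_{ij}$ are orthonormal, so (b) follows by applying Bessel's inequality to each entry of $\Pi - H$.
\end{proof}

\section{Rigidity of Polytopes with Few Faces} \label{s:rigid}

This section bounds certain third derivatives of the smoothed potential in terms of the number of faces. Let $T_\sigma(w)$ be the $m \times m$ matrix obtained from $H_\sigma(w)$ by taking the trace over the column index:
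\[
  (T_\sigma)_{ik} ~=~ \sum_{j=1}^m \partial_{ij} \partial_{kj}\, \varphi_\sigma .
\]

\begin{lemma}[Rigidity lemma] \label{lem:rigid}
For every polytope $P \subset \RE^{m \times m}$ and every $y \in \RE^{m \times m}$,
\[
  |\nabla T_1(y)|^2 ~\le~ C m \, \frac{\log N(P)}{\log m}.
\]
\end{lemma}

For comparison, the Cauchy--Schwarz inequality and Lemma~\ref{lem:defect} give $|\nabla T_1|^2 \le m |\nabla H_1|^2 \le m^3$. The rigidity lemma improves on this as soon as $\log N(P)$ is much smaller than $m^2 \log m$. It makes no assumption on the size or position of $P$, or on the shapes of its faces.

The number of faces enters the proof only through the following lemma, which bounds the total defect over all scales.

\begin{lemma} \label{lem:scales}
Let $\sigma_j = 2^{-j/2}$ for $j \ge 1$. For every $y \in \RE^{m \times m}$,
\[
  \sum_{j \ge 1} \EE \tr R_{\sigma_j}\Big(y + \sqrt{1 - \sigma_j^2}\; G\Big) ~\le~ 8 \log N(P).
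\]
\end{lemma}

To prove it, we first show that where the defect is large, the cell containing a perturbed point reveals a great deal about the perturbation.

\begin{lemma} \label{lem:local}
Fix $w$ and $\sigma > 0$, and let $Z$ be the face whose cell contains $w + \sigma G$. Then
\[
  \tr R_\sigma(w) ~\le~ 2\, \EE \big| \EE[G \mid Z] \big|^2 .
\]
\end{lemma}

\begin{proof}
Let $f(g) = \pi(w + \sigma g)/\sigma$. This map is Lipschitz, and $\nabla f(g) = \Pi(w + \sigma g)$ almost everywhere. By Lemma~\ref{lem:defect}(a) and (G1),
\[
  \tr R_\sigma(w)
    ~=~ \sum_{d \ge 2} d\, a_d
    ~\le~ 2 \sum_{d \ge 1} (d-1)\, a_d
    ~=~ 2 \left( \EE|\nabla f(G)|^2 - \Var f(G) \right).
\]
Let $\Pi_Z$ be the value of $\Pi$ on the cell of $Z$, and let $\Sigma_Z = \Cov(G \mid Z)$. Then $\EE|\nabla f(G)|^2 = \EE \tr \Pi_Z$. Given $Z$, the variable $f(G)$ is an affine function of $G$ with linear part $\Pi_Z$, and so
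\[
  \Var f(G) ~\ge~ \EE \Var(f(G) \mid Z) ~=~ \EE \tr(\Pi_Z \Sigma_Z).
\]
The cells are convex, so $I - \Sigma_Z$ is positive semidefinite by (G2). It follows that
\[
  \tr R_\sigma(w) ~\le~ 2\, \EE \tr \big(\Pi_Z (I - \Sigma_Z)\big) ~\le~ 2\, \EE \tr (I - \Sigma_Z).
\]
By the law of total variance, $\EE \tr (I - \Sigma_Z) = \EE |\EE[G \mid Z]|^2$.
\end{proof}

We can now sum over the scales.

\begin{proof}[Proof of Lemma~\ref{lem:scales}]
Let $(W_t)_{0 \le t \le 1}$ be a standard Brownian motion in $\RE^{m \times m}$ starting at $y$, and let $Z$ be the face whose cell contains $W_1$. Define
\[
  w_j ~=~ W_{1 - \sigma_j^2}, \qquad
  G_j ~=~ \frac{W_1 - w_j}{\sigma_j}, \qquad
  \mu_j ~=~ \EE[G_j \mid w_j, Z].
\]
The point $w_j$ has the distribution that appears in the $j$th term of the sum, and $G_j$ is a standard Gaussian matrix independent of $w_j$. Applying Lemma~\ref{lem:local} conditionally on $w_j$ gives
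\begin{equation} \label{eq:mu}
  \EE \tr R_{\sigma_j}(w_j) ~\le~ 2\, \EE|\mu_j|^2 .
\end{equation}

Given $w_j$, the increments $w_{j+1} - w_j$ and $W_1 - w_{j+1}$ are independent, and both are centered Gaussians with covariance $(\sigma_j^2/2) I$. The face $Z$ depends only on $w_j$ and on their sum. By symmetry,
\[
  \EE[w_{j+1} - w_j \mid w_j, Z] ~=~ \frac{\sigma_j}{2}\, \mu_j .
\]
Let $\mathcal{I}_j$ be the mutual information between $w_{j+1} - w_j$ and $Z$, conditioned on $w_j$. It equals the expected relative entropy of the law of $w_{j+1} - w_j$ given $(w_j, Z)$ with respect to its law given $w_j$. By (G3) with $\tau^2 = \sigma_j^2/2$, we have $\mathcal{I}_j \ge \EE|\mu_j|^2/4$.

On the other hand, $Z$ and $w_j$ are independent given $w_{j+1}$. Writing $\Ent$ for Shannon entropy, we obtain
\[
  \mathcal{I}_j ~=~ \Ent(Z \mid w_j) - \Ent(Z \mid w_j, w_{j+1}) ~=~ \Ent(Z \mid w_j) - \Ent(Z \mid w_{j+1}).
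\]
The sum of these differences telescopes, and $Z$ takes $N(P)$ values. Hence $\sum_j \mathcal{I}_j \le \log N(P)$. Together with~\eqref{eq:mu}, this proves the lemma.
\end{proof}

The second ingredient shows that when the defect is small, the factor $m$ in the inequality $|\nabla T_\sigma|^2 \le m |\nabla H_\sigma|^2$ can be removed on average.

\begin{lemma} \label{lem:curvature}
Let $0 < \sigma^2 \le 1/2$, let $y \in \RE^{m \times m}$, and let $w = y + \sqrt{1 - \sigma^2}\, G$. Then
\[
  \EE|\nabla T_\sigma(w)|^2 ~\le~ \EE|\nabla H_\sigma(w)|^2 + 4\, \EE\big[ \|G\|_\infty^2 \tr R_\sigma(w) \big].
\]
\end{lemma}

\begin{proof}
We drop the subscript $\sigma$ from $H$, $R$, and $T$. Given indices $i,j,k,l \in \{1, \ldots, m\}$, we label four positions of an $m \times m$ matrix as
\[
  1 = ij, \qquad 2 = kj, \qquad 3 = il, \qquad 4 = kl .
\]
Sums without a range are over all $i,j,k,l$, and subscripts on a scalar function $u$ denote partial derivatives. For a smooth field $S$ of symmetric $m^2 \times m^2$ matrices, define
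\[
  \LL(S) ~=~ \sum \left( \partial_2 \partial_3 S_{14} - \partial_3 \partial_4 S_{12} \right).
\]
If $S$ is a Hessian then every term vanishes. In particular $\LL(H) = 0$, and so $\LL(H^2) = -\LL(R)$.

For a smooth function $u$, the product rule gives
\[
  \partial_2 \partial_3 (u_1 u_4) - \partial_3 \partial_4 (u_1 u_2)
    ~=~ u_{12} u_{34} - u_{14} u_{23} + u_{123} u_4 - u_{134} u_2 .
\]
Exchanging $j$ and $l$ exchanges position $1$ with $3$ and position $2$ with $4$. Thus the last two terms cancel in the sum, and
\begin{equation} \label{eq:minor}
  \LL(\nabla u \otimes \nabla u) ~=~ \sum u_{12} u_{34} - \sum u_{14} u_{23}.
\end{equation}
The first sum on the right equals $\sum_{i,k} \big( \sum_j \partial_{ij} \partial_{kj} u \big)^2$. In the second, each of the factors $u_{14}$ and $u_{23}$ runs once through all the entries of $\nabla^2 u$. By the Cauchy--Schwarz inequality, that sum is at most $|\nabla^2 u|^2$.

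Apply~\eqref{eq:minor} to each of the $m^2$ first partial derivatives $u$ of $\varphi_\sigma$, and add the results. The matrices $\nabla u \otimes \nabla u$ add up to $H^2$, the first sums add up to $|\nabla T|^2$, and the quantities $|\nabla^2 u|^2$ add up to $|\nabla H|^2$. Therefore, at every point,
\begin{equation} \label{eq:pointwise}
  |\nabla T|^2 ~\le~ |\nabla H|^2 + \LL(H^2) ~=~ |\nabla H|^2 - \LL(R).
\end{equation}

It remains to bound the expectation of $-\LL(R)$ at $w$. Let $\tau^2 = 1 - \sigma^2 \ge 1/2$. For positions $a$ and $b$ and any entry $f$ of $R$, two Gaussian integrations by parts give $\EE\, \partial_a \partial_b f(w) = \tau^{-2}\, \EE[f(w) (G_a G_b - \delta_{ab})]$. Positions $3$ and $4$ coincide when $i = k$, and positions $2$ and $3$ coincide when $i = k$ and $j = l$. Hence
\begin{equation} \label{eq:parts}
  -\EE\, \LL(R) ~=~ \tau^{-2}\, \EE \left[ \sum \left( R_{12} G_3 G_4 - R_{14} G_2 G_3 \right) - (m-1) \tr R \right].
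\end{equation}
Since $R$ is positive semidefinite, it is a sum of terms $A \otimes A$ with $A \in \RE^{m \times m}$, whose traces $|A|^2$ add up to $\tr R$. The contribution of one such term to the inner sum of~\eqref{eq:parts} is
\[
  \sum \left( A_{ij} A_{kj} G_{il} G_{kl} - A_{ij} A_{kl} G_{kj} G_{il} \right)
    ~=~ |G^{\top} A|^2 - \tr\big( (A G^{\top})^2 \big)
    ~\le~ 2\, \|G\|_\infty^2 \, |A|^2 .
\]
Thus $-\EE\,\LL(R) \le 4\, \EE[\|G\|_\infty^2 \tr R]$, and the lemma follows from~\eqref{eq:pointwise}.
\end{proof}

We finish the section by combining the two ingredients.

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
If $P$ is a single point then $T_1 = 0$, so assume that $N(P) \ge 2$. Consider the first $\floor{\log_2 m} \ge (\log m)/2$ terms of the sum in Lemma~\ref{lem:scales}, and take the smallest. This gives a scale $\sigma$ with $1/m \le \sigma^2 \le 1/2$ such that, for $w = y + \sqrt{1 - \sigma^2}\, G$,
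\[
  v ~:=~ \EE \tr R_\sigma(w) ~\le~ \frac{16 \log N(P)}{\log m}.
\]
By Lemma~\ref{lem:defect}(c) and Jensen's inequality, $|\nabla T_1(y)|^2 \le \EE|\nabla T_\sigma(w)|^2$. It therefore suffices to bound the two terms in Lemma~\ref{lem:curvature}.

By Lemma~\ref{lem:defect}(b), the first term is at most $v/\sigma^2 \le m v$. For the second, (G5) shows that $\|G\|_\infty > 3\sqrt{m}$ with probability at most $e^{-m/2}$. On this event we use $\tr R_\sigma \le m^2$, the Cauchy--Schwarz inequality, and $\EE\|G\|_\infty^4 \le \EE|G|^4 \le 4m^4$. The result is
\[
  \EE\big[ \|G\|_\infty^2 \tr R_\sigma(w) \big] ~\le~ 9 m v + 2 m^4 e^{-m/4}.
\]
Altogether, $|\nabla T_1(y)|^2 \le 37 m v + O(1)$. Since $m \log N(P) / \log m \ge 1$, the additive constant can be absorbed into $C$.
\end{proof}

\section{Lower Bounds for Approximating Polytopes} \label{s:approx}

We apply the rigidity lemma by testing a polytope against two random matrices. One is the Gaussian matrix $G$. For the other, fix an integer $p$ with $1 \le p \le m$, let $U$ and $V$ be standard Gaussian matrices of sizes $m \times p$ and $p \times m$, independent of each other and of $G$, and set
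\[
  X_p ~=~ \frac{UV}{\sqrt{p}} .
\]
This matrix has rank $p$, and its entries have the same means and covariances as those of $G$. In particular, $\EE|X_p| \le m$.

The body $m^{-1/2} S_\infty^m$ lies in the Euclidean unit ball. Its support function is of order $m$ at $G$, but at most $\sqrt{pm}$ on average at $X_p$. The next lemma says that a polytope that preserves this gap has many faces. All of our lower bounds follow from it.

\begin{lemma} \label{lem:criterion}
Let $P \subset \RE^{m \times m}$ be a polytope and let $1 \le p \le m$. Suppose that
\begin{enumerate}
\item $P$ contains $m^{-1/2} S_\infty^m$, and
\item $\EE\, h_P(X_p) \le m/10$.
\end{enumerate}
Then $\log N(P) \ge c\, p^2 \log m$.
\end{lemma}

Before proving this, we show that the smoothed potential of a polytope with few faces has nearly the same mean on the two test matrices.

\begin{lemma} \label{lem:compare}
For every polytope $P \subset \RE^{m \times m}$ and $1 \le p \le m$,
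\[
  \left| \EE\, \varphi_1(\sqrt{3}\, G) - \EE\, \varphi_1(\sqrt{3}\, X_p) \right|
    ~\le~ C\, \frac{m^2}{p} \sqrt{\frac{\log N(P)}{\log m}} .
\]
\end{lemma}

\begin{proof}
For $0 \le t \le 1$, let $Y_t = \sqrt{3t}\, X_p + \sqrt{3(1-t)}\, G$, and let $M = UU^{\top}/p - I$. Given $U$, the columns of $Y_t$ are independent centered Gaussian vectors with covariance matrix $3(I + tM)$. Applying (G4) conditionally on $U$, and recalling the definition of $T_1$, we obtain
\begin{equation} \label{eq:interp}
  \EE\, \varphi_1(Y_1) - \EE\, \varphi_1(Y_0) ~=~ \frac{3}{2} \int_0^1 \EE \ang{M, T_1(Y_t)} \, dt .
\end{equation}

To bound the integrand, we condition on $V$ and $G$ instead, and write $\EE_U$ and $\Var_U$ for the mean and variance over $U$. We have $\EE M = 0$ and $\EE|M|^2 = m(m+1)/p \le 2m^2/p$. By the Cauchy--Schwarz inequality,
\[
  \left| \EE_U \ang{M, T_1(Y_t)} \right| ~\le~ \left( \frac{2m^2}{p} \cdot \Var_U T_1(Y_t) \right)^{1/2}.
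\]
The map $U \mapsto Y_t$ is affine, with Lipschitz constant at most $\sqrt{3/p}\, \|V\|_\infty$. Let $\Lambda = \sup_y |\nabla T_1(y)|$. By the chain rule and the last assertion of (G1),
\[
  \Var_U T_1(Y_t) ~\le~ \frac{3}{p}\, \|V\|_\infty^2 \, \Lambda^2 .
\]
By (G5), $\EE\|V\|_\infty \le 2\sqrt{m}$. Thus the integrand in~\eqref{eq:interp} is $O(m^{3/2} \Lambda / p)$ in absolute value. Substituting the bound on $\Lambda$ from Lemma~\ref{lem:rigid} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:criterion}]
Let $\lambda = m/5$, and let $\varphi$ be the potential of $\lambda P$, which has the same number of faces as $P$. We will show that the difference in Lemma~\ref{lem:compare} is at least $m^2/50$.

Since $P$ contains the origin, $\varphi(0) = 0$, and convexity gives $\varphi(2y) \ge 2\varphi(y)$. The sum of $\sqrt{3}\,G$ and an independent copy of $G$ is distributed as $2G$. Therefore
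\[
  \EE\, \varphi_1(\sqrt{3}\, G) ~=~ \EE\, \varphi(2G) ~\ge~ 2\, \EE\, \varphi(G).
\]
From~\eqref{eq:potential} we have $\varphi(y + z) \le \varphi(y) + \lambda h_P(z)$. By Property~2,
\[
  \EE\, \varphi_1(\sqrt{3}\, X_p) ~=~ \EE\, \varphi(G + \sqrt{3}\, X_p) ~\le~ \EE\, \varphi(G) + \frac{\sqrt{3}}{10}\, \lambda m .
\]

Next we bound $\EE\,\varphi(G)$ from below. Let $Q$ be an orthogonal matrix with $\ang{Q, G} = \|G\|_1$. By Property~1, the point $\lambda Q/\sqrt{m}$ lies in $\lambda P$, and its Euclidean norm is $\lambda$. Hence $\varphi(G) \ge \lambda \|G\|_1/\sqrt{m} - \lambda^2/2$. From $|G|^2 \le \|G\|_1 \|G\|_\infty$ and the Cauchy--Schwarz inequality, we get $(\EE|G|)^2 \le \EE\|G\|_1 \cdot \EE\|G\|_\infty$. Moreover, $(\EE|G|)^2 \ge m^2 - 1 \ge 3m^2/4$ by (G1), and $\EE\|G\|_\infty \le 2\sqrt{m}$ by (G5). Thus $\EE\|G\|_1 \ge 3m^{3/2}/8$.

Combining these estimates yields
\[
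  \EE\, \varphi_1(\sqrt{3}\, G) - \EE\, \varphi_1(\sqrt{3}\, X_p)
    ~\ge~ \left( \frac{3}{8} - \frac{\sqrt{3}}{10} \right) \lambda m - \frac{\lambda^2}{2}
    ~\ge~ \frac{\lambda m}{5} - \frac{\lambda^2}{2}
    ~=~ \frac{m^2}{50}.
\]
By Lemma~\ref{lem:compare}, it follows that $\sqrt{\log N(P)/\log m} = \Omega(p)$.
\end{proof}

It remains to verify the two properties of Lemma~\ref{lem:criterion} for each of our bodies.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound was proved after Lemma~\ref{lem:upper}. For the lower bounds, let $K \subseteq P \subseteq DK$.

\medskip\noindent\textbf{Case 1: $K = S_q^m$ with $q > 2$.}
Here $\theta = 1/2 - 1/q$. Let $P' = m^{-\theta} P$. Since $\|A\|_q \le m^{1/q} \|A\|_\infty$ for all $A$, the polytope $P'$ contains $m^{-1/2} S_\infty^m$. The support function of $S_q^m$ is $\|\cdot\|_{q'}$, where $1/q' = 1 - 1/q = 1/2 + \theta$. As $X_p$ has at most $p$ nonzero singular values, H\"older's inequality gives $\|X_p\|_{q'} \le p^{\theta} |X_p|$. Hence
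\[
  \EE\, h_{P'}(X_p) ~\le~ D \left( \frac{p}{m} \right)^{\theta} m .
\]
Let $p = \floor{m (10D)^{-1/\theta}}$. If $p \ge 1$, then Lemma~\ref{lem:criterion} applies to $P'$, and $p \ge m (10D)^{-1/\theta}/2$. This gives the bound in~(ii). If $p = 0$, then that bound is less than $c \log m$, and it follows from Lemma~\ref{lem:faces}.

\medskip\noindent\textbf{Case 2: $K = S_q^m$ with $q < 2$.}
The polytope $D P^\circ$ is a $D$-approximating polytope for $K^\circ = S_{q'}^m$, and $q' > 2$ has the same value of $\theta$ as $q$. By Lemma~\ref{lem:faces}, this reduces to Case~1, and (ii) is proved. Taking $\theta = 1/2$ gives (i) for the operator norm and the trace norm.

\medskip\noindent\textbf{Case 3: $K$ is the spectraplex or the elliptope.}
Let $k = \floor{m/2} \ge 2$. Let $E$ be the space of matrices
\[
  \begin{pmatrix} 0 & A \\ A^{\top} & 0 \end{pmatrix}, \qquad A \in \RE^{k \times k},
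\]
padded with a zero row and column if $m$ is odd. Such a matrix has zero diagonal, and its smallest eigenvalue is $-\|A\|_\infty$. Given our choice of origin, $K \cap E$ is therefore a copy of $S_\infty^k$ for the elliptope, and of $S_\infty^k/m$ for the spectraplex. The polytope $P \cap E$ is a $D$-approximating polytope for this section. Case~1 is valid for all matrix sizes $k \ge 2$, so Lemma~\ref{lem:faces} gives $\log N(P) \ge \log N(P \cap E) = \Omega(k^2 (\log k) / D^4)$, as required.

\medskip\noindent\textbf{Case 4: $K$ is the unit ball of $\gamma_2$.}
The trace norm of a product is at most the product of the Euclidean norms of its factors, so $K \subseteq m S_1^m$. Let $P' = D \sqrt{m}\, P^\circ$. Since $P \subseteq D m S_1^m$, the polytope $P'$ contains $m^{-1/2} S_\infty^m$. Since $K \subseteq P$, we have $h_{P'} \le D \sqrt{m}\, \gamma_2$.

Let $p = \floor{m/(40D)^2}$, and suppose first that $p \ge 2 \log m$. Using the factorization that defines $X_p$, together with (G5), we obtain
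\[
  \EE\, h_{P'}(X_p)
    ~\le~ D \sqrt{m} \cdot \frac{(\sqrt{p} + \sqrt{2 \log m})^2}{\sqrt{p}}
    ~\le~ 4 D \sqrt{m p}
    ~\le~ \frac{m}{10}.
\]
Lemma~\ref{lem:criterion} now gives the bound, because $N(P') = N(P)$. If instead $p < 2 \log m$, then $m^2 (\log m)/D^4 = O(\log^3 m)$, and the bound follows from Lemma~\ref{lem:faces}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bm}]
Let $m = \floor{\sqrt{n}}$ and $K = S_\infty^m \times [-1,1]^{n - m^2}$. Suppose that an affine image $P'$ of $P$ satisfies $K \subseteq P' \subseteq DK + b$. Since $0 \in K$ and $K$ is symmetric, $b \in DK$, and so $P' \subseteq 2DK$. The section of $P'$ by the subspace $\RE^{m \times m} \times \{0\}$ is thus a $2D$-approximating polytope for $S_\infty^m$. By Lemma~\ref{lem:faces} and Theorem~\ref{thm:main}, $\log N(P) = \Omega(n (\log n) / D^4)$. Solving for $D$ gives the result.
\end{proof}

\section{Conclusions and Open Problems} \label{s:conclusion}

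We have shown that no constant approximation factor can be guaranteed by polytopes with $2^{O(n)}$ faces. For each fixed factor, the operator norm ball and its relatives require $n^{\Theta(n)}$ faces, where the constants in the exponent depend on the factor. We have not determined this dependence. In particular, we do not know the best factor that $2^{O(n)}$ faces can achieve for all symmetric bodies. Theorem~\ref{thm:bm} shows that it is $\Omega(\log^{1/4} n)$, while John's theorem and Kashin's polytope show that it is $O(\sqrt{n})$. Is it polylogarithmic in $n$, or is it a power of $n$?

Our argument counts faces of all dimensions together, and it gives no information about the two ends of the face lattice. Does every symmetric body have a constant-factor approximation with $2^{O(n)}$ vertices and $2^{O(n)}$ facets at the same time? By Theorem~\ref{thm:main}, such an approximation to the operator norm ball would still have $n^{\Omega(n)}$ faces of intermediate dimensions.

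\end{document}
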